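\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Type II and self-similar blow-up for supercritical
biharmonic and polyharmonic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $u_t+(-\Delta)^mu=|u|^{p-1}u$ for $n>2m$ and $p>(n+2m)/(n-2m)$, in $\R^n$ and in arbitrary smooth bounded domains under Dirichlet conditions. Above the Joseph--Lundgren threshold we construct, for every order $m$, solutions with blow-up of type II. The blow-up takes place at finitely many prescribed points, with rates chosen independently from an explicit infinite sequence. In the same range we prove nonlinear asymptotic stability of regular steady states. The parabolic arguments use neither symmetry nor a comparison principle.

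Below the threshold we show that the biharmonic equation has infinitely many positive self-similar solutions which blow up at a single point.
\end{abstract}

\section{Introduction and main results}

This paper is concerned with the formation of singularities in the supercritical problem
\begin{equation}\label{pde}
\left\{\begin{array}{ll}
u_t+(-\Delta)^mu=|u|^{p-1}u & \mbox{in }\Omega\times(0,T),\\
u=\partial_\nu u=\dots=\partial_\nu^{m-1}u=0 & \mbox{on }\partial\Omega\times(0,T),
\end{array}\right.
\end{equation}
where $n>2m$, $p>\frac{n+2m}{n-2m}$, and $\Omega$ is either $\R^n$ or a bounded $C^\infty$ domain. We have mainly the biharmonic case $m=2$ in mind. We write $r=|x|$ and
$$
\theta=\frac{2m}{p-1},\qquad a=\frac{n-2m}{2},\qquad
Q(\alpha)=\prod_{j=0}^{m-1}\left((a+2j)^2-(a-\alpha)^2\right),
$$
so that $0<\theta<a$ and $(-\Delta)^mr^{-\alpha}=Q(\alpha)r^{-\alpha-2m}$. The equation has the singular steady state
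$$
u_s(r)=Lr^{-\theta},\qquad L^{p-1}=K_0:=Q(\theta).
$$
The function $Q$ increases on $(0,a)$, and $Q(a)$ is the best constant in the Hardy--Rellich inequality \cite{DH}
\begin{equation}\label{hardy}
\int_{\R^n}|\nabla^m\varphi|^2\,dx\ge Q(a)\int_{\R^n}r^{-2m}\varphi^2\,dx,\qquad\varphi\in H^m(\R^n).
\end{equation}
If $U$ is a steady state in $\R^n$, so is $U_\mu(x):=\mu^{-\theta}U(x/\mu)$ for every $\mu>0$.

For $m=2$, Gazzola and Grunau \cite{GG} obtained a positive regular radial steady state $U$ with $U/u_s\to1$ at infinity. They also found the analogue $p_c$ of the Joseph--Lundgren exponent \cite{JL}. It is finite exactly for $n\ge13$, and one has $pK_0>Q(a)$ for $p<p_c$ and $pK_0<Q(a)$ for $p>p_c$. Karageorgis \cite{K1} showed that $U$ lies below $u_s$ and is linearly stable if $p\ge p_c$. Ferrero, Grunau and Karageorgis \cite{FGK} showed that $U$ oscillates around $u_s$ if $p<p_c$. The role of $p_c$ in the elliptic theory was further clarified in \cite{DDWW,DFG}.

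These results are modelled on the second order theory \cite{W}, where the alternative between ordering and oscillation governs the dynamics. Recall that blow-up at time $T$ is of \emph{type I} if $(T-t)^{1/(p-1)}\|u(t)\|_\infty$ stays bounded, and of \emph{type II} otherwise. Let $m=1$. Above the Joseph--Lundgren exponent the steady states are asymptotically stable \cite{GNW}, and Herrero and Vel\'azquez \cite{HV} discovered radial blow-up of type II; see also \cite{Mi}. Collot \cite{Co} constructed such blow-up in general bounded domains when $p$ is an odd integer. Below this exponent there are infinitely many self-similar solutions \cite{BQ,Le,Tr}, and radial blow-up in a ball is of type I \cite{MM}.

For $m\ge2$ there is no comparison principle, intersection numbers need not decrease, and the linearization in similarity variables is not self-adjoint. Blow-up of type I governed by the equation $u'=u^p$ was constructed for odd $m$ in \cite{GNZ}. Nonconstant self-similar solutions and type II blow-up near $u_s$ have been predicted by formal and numerical arguments, see Budd, Galaktionov and Williams \cite{BGW} and Galaktionov \cite{Ga}. To our knowledge, neither has been established rigorously for the supercritical problem (\ref{pde}).

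We first assume that
\begin{equation}\label{JL}
pK_0<Q(a).
\end{equation}
For $m=2$ this means $n\ge13$ and $p>p_c$. For any given $m$ and $p>1$ it holds in all large dimensions. We define $\gamma\in(\theta,a)$ by $Q(\gamma)=pK_0$. By Lemma~\ref{steady} below there is a regular steady state $U$ with $0<U\le u_s$ and $u_s-U\sim r^{-\gamma}$ at infinity. Our main result is the following.

\begin{theorem}\label{typeII}
Let $m\ge1$ and assume $(\ref{JL})$. Let $x_1,\dots,x_I\in\Omega$ be distinct points and let $\ell_1,\dots,\ell_I$ be integers larger than $(\gamma-\theta)/(2m)$. Then for every small $T>0$ problem $(\ref{pde})$ has a classical solution $u$, bounded outside every neighbourhood of the points $(x_i,T)$, such that
$$
\lim_{(x,t)\to(x_i,T)}\frac{u(x,t)}{U_{\mu_i(t)}(x-x_i)}=1,\qquad
\mu_i(t)=(T-t)^{\ell_i/(\gamma-\theta)}.
$$
In particular, with $\ell=\max\ell_i$,
$$
\|u(t)\|_\infty\sim\|U\|_\infty\,(T-t)^{-\frac{2m\ell}{(\gamma-\theta)(p-1)}}\qquad\mbox{as }t\uparrow T,
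$$
and the blow-up is of type II.
\end{theorem}

For $m=1$ these are the rates of \cite{HV}, and no arithmetic condition on $p$ is needed. The same method turns the linear stability of \cite{K1} into nonlinear stability.

\begin{theorem}\label{stable}
Let $m\ge1$, $\Omega=\R^n$, assume $(\ref{JL})$, and let $\gamma<\sigma<\alpha<a$. There are $\eps_0,C>0$ with the following property. If $u_0$ is continuous and $|u_0-U|\le\eps(1+r)^{-\alpha}$ with $\eps\le\eps_0$, then the solution of $(\ref{pde})$ with initial value $u_0$ is global and
$$
|u(x,t)-U(x)|\le C\eps\,(1+r)^{-\sigma}\big(1+r+t^{1/2m}\big)^{-(\alpha-\sigma)}.
$$
\end{theorem}

Convergence to $U$ fails for $\alpha=\gamma$, because $\sup\,(1+r)^\gamma|U_\mu-U|\to0$ as $\mu\to1$.

In the complementary range, the oscillations found in \cite{FGK} produce a different kind of singularity.

\begin{theorem}\label{selfsimilar}
Let $m=2$ and $\frac{n+4}{n-4}<p<p_c$, where $p_c=\infty$ for $5\le n\le12$. Let $U$ be the steady state of \cite{GG} with $U(0)=1$. Then there are infinitely many positive radial functions $\Theta_j\in C^\infty(\R^n)$ such that
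$$
u(x,t)=(T-t)^{-1/(p-1)}\,\Theta_j\big(x/(T-t)^{1/4}\big)
$$
solves $u_t+\Delta^2u=u^p$ in $\R^n$. The limits $L_j=\lim_{r\to\infty}r^\theta\Theta_j(r)\in(0,\infty)$ exist, so that $u$ blows up only at the origin, with final profile $L_jr^{-\theta}$. Moreover $\Theta_j/U_{\mu_j}\to1$ uniformly in $\R^n$ for a sequence $\mu_j\to0$.
\end{theorem}

We do not treat the borderline case $pK_0=Q(a)$, for which we refer to \cite{Se} when $m=1$. Nor do we exclude type II blow-up for $p<p_c$.

The approximate solution behind Theorem~\ref{typeII} follows the matching of \cite{HV}. The main point is to correct it without modulation equations and without spectral theory in similarity variables. We use a weight which decays slightly faster than $r^{-\gamma}$ between the scales $\mu$ and $(T-t)^{1/2m}$. The linear estimate in this weight is reduced by rescaling to Liouville theorems, in the spirit of \cite{BK,Si}. The limiting equations are autonomous, so that (\ref{hardy}) applies to them. For Theorem~\ref{selfsimilar} we match inner and outer solutions, as was done for $m=1$ in \cite{CRS}.

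Throughout, $F(u)=|u|^{p-1}u$ and $\Lambda=r\partial_r+\theta$.

\section{Entire solutions: Liouville theorems for the linearized equation}

In this and the next section we assume (\ref{JL}), put $\kappa=\gamma-\theta$ and fix $0<\eta<\min\{1,\kappa,a-\gamma\}$. For $m=2$ the following lemma is essentially known \cite{GG,K1,K2}. We include a proof for all $m$, by a monotone iteration familiar from travelling fronts \cite{Di}.

\begin{lemma}\label{steady}
There is a radial solution $U\in C^\infty(\R^n)$ of $(-\Delta)^mU=U^p$ with $U>0$ and $0\le u_s-U\le r^{-\gamma}$ such that, as $r\to\infty$,
\begin{equation}\label{tail}
U=u_s-r^{-\gamma}+O(r^{-\gamma-\eta}),\qquad\Lambda U=\kappa r^{-\gamma}+O(r^{-\gamma-\eta}).
\end{equation}
\end{lemma}

\begin{proof}
Let $G$ denote convolution with the positive fundamental solution of $(-\Delta)^m$. Then $G(r^{-\alpha-2m})=r^{-\alpha}/Q(\alpha)$ for $0<\alpha<2a$. Put $y_0=(u_s-r^{-\gamma})_+$ and $y_{k+1}=G(y_k^p)$. By convexity, $y_0^p\ge u_s^p-pK_0r^{-\gamma-2m}$, and so $y_1\ge y_0$. Hence the $y_k$ increase to a function $U$ with $y_0\le U\le u_s$ and $U=G(U^p)>0$.

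Let $e_k=y_k-u_s+r^{-\gamma}\ge0$. Since $0\le u_s-y_k\le\min\{u_s,r^{-\gamma}\}$ and $(1-z)^p\le1-pz+Cz^{1+\eta/\kappa}$ on $[0,1]$, we have
$$
e_{k+1}\le G\left(pK_0r^{-2m}e_k+Cr^{-\gamma-\eta-2m}\right).
$$
As $Q(\gamma+\eta)>pK_0$, the inequality $e_k\le Mr^{-\gamma-\eta}$ follows by induction if $M$ is large. This proves the first part of (\ref{tail}). The function $e=U-u_s+r^{-\gamma}$ then satisfies $(-\Delta)^me=O(r^{-\gamma-\eta-2m})$, and the second part follows from interior estimates.

It remains to prove regularity at the origin. By scaling, $r^\theta y_{k+1}$ is obtained from $(r^\theta y_k)^p$ by a convolution in the variable $\log r$, with a positive kernel of mass $1/K_0$. Therefore $r^\theta U$ is nondecreasing. Its limit $c$ at $r=0$ satisfies $c=c^p/K_0$ and $c<L$, so $c=0$. Choose $\alpha\in(0,\theta)$ with $\alpha p<2m$, and a ball $B$ around $0$ in which $r^{2m}U^{p-1}\le Q(\alpha)/2$. Then $U=\mathcal KU+h$, where $\mathcal Kv=G(1_BU^{p-1}v)$ and $h$ is bounded. We have $\mathcal Kr^{-\alpha}\le\frac12r^{-\alpha}$ and $\mathcal Kr^{-\theta}\le\frac12r^{-\theta}$, so $U=\sum_j\mathcal K^jh\le Cr^{-\alpha}$ in $B$. Thus $U=G(U^p)$ is bounded, and hence smooth.
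\end{proof}

In particular $U_\mu$ is comparable to $(\mu+r)^{-\theta}$. We put
$$
V_\mu=pU_\mu^{p-1}\quad(\mu>0),\qquad V_0=pK_0r^{-2m},\qquad H=(-\Delta)^m-V_0 ,
$$
so that $0<V_\mu\le V_0$. For a constant $\eps\ge0$ we study solutions of
\begin{equation}\label{ancient}
\phi_t+(-\Delta)^m\phi=V_\eps\phi\qquad\mbox{in }(\R^n\setminus\{0\})\times(-\infty,t_0).
\end{equation}
Given $\sigma\in(\gamma,a)$ and $b>0$, let
$$
w_0(x,t)=r^{-\sigma}\big(r+|t|^{1/2m}\big)^b .
$$
We denote by $\PP$ the space of real solutions of $P_t+HP=0$ in $(\R^n\setminus\{0\})\times\R$ which are polynomials in $t$ and satisfy $|P|\le Cw_0$ for $t\le-1$.

\begin{proposition}\label{liouville}
Let $\gamma<\sigma<a$ and $b>0$.
\begin{itemize}
\item[(i)] A solution of $(\ref{ancient})$ with $|\phi|\le Cr^{-\sigma}$ vanishes identically.
\item[(ii)] The space $\PP$ has finite dimension, consists of real analytic functions, and is invariant under the dilations $(x,t)\mapsto(\lambda x,\lambda^{2m}t)$. If $\eps=0$ and $t_0\le0$, every solution of $(\ref{ancient})$ with $|\phi|\le Cw_0$ is the restriction of an element of $\PP$.
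\item[(iii)] There is a countable set $\Sigma$, depending only on $m,n,p$, such that for $b-\sigma\notin\Sigma$ no nonzero $P\in\PP$ satisfies $|P|\le Cw_0$ for all $t<0$.
\end{itemize}
\end{proposition}

The proof rests on the next lemma. It adapts an argument known for ancient solutions of the heat equation, see \cite{CM,LZ}.

\begin{lemma}\label{polynomial}
Let $\phi$ solve $(\ref{ancient})$ and let $|\phi|\le Cr^{-\sigma}(1+r+|t|)^N$ with $0<\sigma<a$. Then $\phi$ is a polynomial in $t$, of degree bounded in terms of $m,n,N$.
\end{lemma}

\begin{proof}
We may take $t_0=0$. It suffices to treat one-sided mollifications of $\phi$ in time. So we may assume that all $\partial_t^k\phi$ satisfy the hypotheses, up to $t=0$. Interior estimates on parabolic cylinders of radius $r/2$ give $|\nabla^j\partial_t^k\phi|\le Cr^{-\sigma-j}$ for $j<2m$ and $r\le1$, locally uniformly in $t$.

Let $Z_\lambda=B_\lambda\times(-\lambda^{2m},0]$. Let $\xi=\xi_1(x)\xi_2(t)$ be a standard cut-off function which equals $1$ in $Z_\lambda$ and is supported in $Z_{2\lambda}$. Then $\psi=\xi\phi$ solves
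$$
\psi_t+(-\Delta)^m\psi-V_\eps\psi=g:=\xi_t\phi+[(-\Delta)^m,\xi]\phi .
$$
The commutator is supported in $\lambda\le r\le2\lambda$, and $V_\eps\le C\lambda^{-2m}$ for $r\ge\lambda/2$. Hence interior $L^2$ estimates give $\|g\|_{L^2}\le C\lambda^{-2m}\|\phi\|_{L^2(Z_{3\lambda})}$. We multiply by $\psi_t$ and integrate by parts outside a small ball $B_s$. The boundary terms are $O(s^{2a-2\sigma})$ and disappear as $s\to0$. We obtain
$$
\iint\psi_t^2+\frac12\int\left(|\nabla^m\psi|^2-V_\eps\psi^2\right)(x,0)\,dx=\iint g\psi_t .
$$
Since $\psi(\cdot,0)\in H^m(\R^n)$, the second term is nonnegative by (\ref{hardy}) and (\ref{JL}). Thus
$$
\|\phi_t\|_{L^2(Z_\lambda)}\le C\lambda^{-2m}\|\phi\|_{L^2(Z_{3\lambda})}.
$$
We apply this successively to $\phi,\dots,\partial_t^{k-1}\phi$ and let $\lambda\to\infty$. As $\|\phi\|_{L^2(Z_\lambda)}$ grows at most like a fixed power of $\lambda$, it follows that $\partial_t^k\phi=0$ for $k\ge k(m,n,N)$.
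\end{proof}

\begin{proof}[Proof of Proposition~\ref{liouville}]
(i) By Lemma~\ref{polynomial}, $\phi$ is independent of $t$. The function $\phi-G(V_\eps\phi)$ is polyharmonic for $r>0$ and bounded by $Cr^{-\sigma}$. Since $0<\sigma<n-2m$, its singularity is removable and it vanishes identically. Hence
$$
\sup r^\sigma|\phi|\le\frac{pK_0}{Q(\sigma)}\,\sup r^\sigma|\phi|,
$$
and $pK_0=Q(\gamma)<Q(\sigma)$ forces $\phi=0$.

(ii) Let $\phi$ be an element of $\PP$ or a solution as in the statement. By Lemma~\ref{polynomial}, $\phi=\sum_{j<k}t^j\phi_j(x)$ with a fixed $k$. Evaluating at $k$ different times gives $|\phi_j|\le Cr^{-\sigma}(1+r)^b$. So for every $\tau>0$ the polynomial extension is bounded by a multiple of $w_0$ on $t\le-\tau$. This proves $\phi\in\PP$ as well as the invariance under dilations.

We have $H\phi_j=-(j+1)\phi_{j+1}$ and therefore $H^k\phi_j=0$. If $Y$ is a spherical harmonic of degree $l$, then $H(r^\beta Y)=(Q_l(\beta)-pK_0)r^{\beta-2m}Y$, where
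$$
Q_l(\beta)=\prod_{j=0}^{m-1}\left((a+l+2j)^2-(a+\beta)^2\right).
$$
The coefficient of $Y$ in $\phi_j$ thus solves an Euler equation. It is a combination of functions $r^\beta(\log r)^h$ with $Q_l(\beta-2mi)=pK_0$ for some $0\le i<k$. The bound on $\phi_j$ requires $-\sigma\le\re\beta\le b-\sigma$. On any fixed vertical strip, $|Q_l|\to\infty$ uniformly as $l\to\infty$. So only finitely many $l$ occur, and $\PP$ lies in the span of finitely many functions $t^jr^\beta(\log r)^hY$.

(iii) Let $\Sigma$ consist of the numbers $\re\beta+2mi$, where $i\ge0$ is an integer and $Q_l(\beta)=pK_0$ for some $l$. Suppose that $|P|\le Cw_0$ for all $t<0$, and fix $x\ne0$ and $t<0$. The function $\lambda\mapsto\lambda^{\sigma-b}P(\lambda x,\lambda^{2m}t)$ is bounded on $(0,\infty)$. It is also a finite combination of functions $\lambda^z(\log\lambda)^h$ with $\re z\ne0$. Hence it vanishes.
\end{proof}

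\section{The initial boundary value problem}

We use two classical facts. First, the kernel of $\partial_t+(-\Delta)^m$ in $\Omega$ under Dirichlet conditions satisfies
$$
|K(t,x,y)|\le Ct^{-n/2m}\exp\left(-c\,(|x-y|^{2m}/t)^{1/(2m-1)}\right)
$$
for $0<t\le1$, and for all $t>0$ if $\Omega=\R^n$; see \cite{EI}. For these $t$ it follows that
\begin{equation}\label{kernel}
\int_\Omega|K(t,x,y)|\,|y|^\beta\,dy\le C_\beta\big(|x|+t^{1/2m}\big)^\beta\qquad(\beta>-n).
\end{equation}
Solutions in $\Omega$ are understood as given by Duhamel's formula and bounded on compact time intervals. Second, suppose that $\phi$ and $\phi_t+(-\Delta)^m\phi$ are bounded in a parabolic cylinder. Then interior $L^q$ estimates bound $\phi$ and its space derivatives of order less than $2m$ in a H\"older norm, on any smaller cylinder with the same final time. This gives the compactness in all rescaling arguments below.

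We begin with one blow-up point $0\in\Omega$ and one integer $\ell>\kappa/(2m)$, and we move the blow-up time to $t=0$. Put
$$
q=\frac{2m\ell}{\kappa}>1,\qquad R(t)=|t|^{1/2m},\qquad\mu(t)=R(t)^q,\qquad
\delta=\frac{(q-1)\eta}{2},\qquad b=2m\ell+\delta .
$$
We fix $\sigma\in(\gamma,a)$ with $q(\sigma-\gamma)\le\delta/2$ and $b-\sigma\notin\Sigma$. For $T\le1/2$ and $-2T\le t<0$ let
$$
\rho=\mu+\min\{r,1\},\qquad d=R+\min\{r,1\},\qquad
\rho_T=\min\{\rho,T^{1/2m}\},\qquad w=\rho^{-\sigma}d^{\,b},
$$
and define
$$
\|\phi\|=\sup\frac{|\phi|}{w},\qquad\|f\|_*=\sup\frac{\rho_T^{2m}|f|}{w}.
$$
The suprema are taken over $\Omega$ and the time interval under consideration. Constants are independent of $T$.

\begin{proposition}\label{inverse}
For small $T$ there is a linear operator $\mathcal S$ which assigns to every measurable $f$ with $\|f\|_*<\infty$ a solution $\phi=\mathcal Sf$ of
$$
\phi_t+(-\Delta)^m\phi=V_{\mu(t)}\phi+f\qquad\mbox{in }\Omega\times[-T,0)
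$$
such that $\|\phi\|\le C\|f\|_*$. On compact subsets of $\Omega\setminus\{0\}$ one has in addition $|\nabla^j\phi|\le CT^{-j/2m}\|f\|_*$ for $j<2m$.
\end{proposition}

The value of $\phi$ at time $-T$ is not prescribed. We generate it by a finite dimensional source acting during $[-2T,-T]$. Fix a smooth function $\vartheta$ with $\vartheta=0$ on $(-\infty,-2]$ and $\vartheta=1$ on $[-1,\infty)$. For $P\in\PP$ let
$$
\|P\|_T=\sup_{x\neq0,\ -2T\le t\le-T}\frac{|P|}{w_0},\qquad
g_P=\frac1T\,\vartheta'\Big(\frac tT\Big)\,P\,1_{\{\mu<r<1\}},
$$
so that $\|g_P\|_*\le C\|P\|_T$. For $0\le\tau\le T/2$ let $A_\tau=\{\tau<r^{2m}<2\tau,\ -2\tau<t<-\tau\}$. We extend $f$ by zero to $t<-T$ and consider the following problem for the pair $(\phi,P)$:
\begin{equation}\label{aux}
\left\{\begin{array}{ll}
\phi_t+(-\Delta)^m\phi=V_{\mu(t)}\phi+f+g_P & \mbox{in }\Omega\times(-2T,-\tau),\\[1mm]
\phi(\cdot,-2T)=0,\\[1mm]
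\iint_{A_\tau}\phi\,\widetilde P\,dx\,dt=0 & \mbox{for all }\widetilde P\in\PP .
\end{array}\right.
\end{equation}
For $\tau=0$ the last condition is void.

\begin{lemma}\label{apriori}
There are $T_0,C>0$ such that for $T\le T_0$ and $0\le\tau\le T/2$ every solution of $(\ref{aux})$ with $\|\phi\|<\infty$ satisfies $\|\phi\|+\|P\|_T\le C\|f\|_*$.
\end{lemma}

\begin{proof}
Otherwise there are $T_k\to0$, $\tau_k$ and solutions with $\|\phi_k\|+\|P_k\|_{T_k}=1$ and $\|f_k\|_*\to0$. We extend $\phi_k$ by zero to $t<-2T_k$ and pass to subsequences whenever needed.

If $\lambda_k>0$ satisfies $\tau_k\le C\lambda_k^{2m}$ and $\lambda_k^{2m}\le CT_k$, we may consider
\begin{equation}\label{rescale}
\widehat\phi_k(x,t)=\lambda_k^{\sigma-b}\phi_k(\lambda_kx,\lambda_k^{2m}t),\qquad
\widehat\tau=\lim\tau_k\lambda_k^{-2m}.
\end{equation}
Then $|\widehat\phi_k|\le w_0$ for $r\le1/\lambda_k$. The rescaled potential is $V_{\widehat\mu}$ with $\widehat\mu=\lambda_k^{q-1}\mu(t)\to0$. The rescaled $f_k$ tend to zero locally uniformly in $r>0$. So $\widehat\phi_k$ converges for $r>0$ and $t<-\widehat\tau$ to a function $\widehat\phi$ with $|\widehat\phi|\le w_0$, and the sequence is locally equicontinuous up to the final time. If $\widehat\tau>0$, then $\widehat\phi$ is orthogonal to $\PP$ on $A_{\widehat\tau}$.

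We first take $\lambda_k=T_k^{1/2m}$. Rescaled in the same way, $P_k$ converges to some $P\in\PP$ with $\|P\|_1=\lim\|P_k\|_{T_k}$, and $\widehat\phi_t+H\widehat\phi=\vartheta'P$. The function $\widehat\phi-\vartheta P$ satisfies the hypotheses of Lemma~\ref{polynomial} and vanishes for $t\le-2$, hence everywhere. So $\widehat\phi=P$ for $-1\le t<-\widehat\tau$. If $\widehat\tau>0$, the orthogonality gives $P=0$ on $A_{\widehat\tau}$, and $P=0$ by analyticity. If $\widehat\tau=0$, then $P=0$ by Proposition~\ref{liouville}\,(iii).

Consequently $g_k=f_k+g_{P_k}$ satisfies $\|g_k\|_*\to0$, and there are points $(x_k,t_k)$ with
\begin{equation}\label{point}
|\phi_k(x_k,t_k)|\ge\tfrac12w(x_k,t_k).
\end{equation}
We distinguish three cases.

\vspace{2mm}\noindent
{\it First case: $|x_k|/R(t_k)\to0$.} Let $\lambda_k=\mu(t_k)+|x_k|$ and $\eps=\lim\mu(t_k)/\lambda_k\in[0,1]$, and consider
\begin{equation}\label{innerscale}
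\phi_k(\lambda_kx,t_k+\lambda_k^{2m}t)/w(x_k,t_k),\qquad t\le0 .
\end{equation}
Since $\lambda_k/R(t_k)\to0$, the functions $\mu$ and $R$ change only by factors $1+o(1)$ on bounded intervals of the new time. So (\ref{innerscale}) converges, locally uniformly where $\eps+r>0$, to a solution of (\ref{ancient}) bounded by $(\eps+r)^{-\sigma}$. By (\ref{point}) the limit is nonzero at a point with $t=0$ and $\eps+r=1$. This contradicts Proposition~\ref{liouville}\,(i).

\vspace{2mm}\noindent
{\it Second case: $cR(t_k)\le|x_k|\le CT_k^{1/2m}$.} We use (\ref{rescale}) with $\lambda_k=|x_k|$. The limit solves (\ref{ancient}) with $\eps=0$ and is nonzero by (\ref{point}). By Proposition~\ref{liouville}\,(ii) it belongs to $\PP$. As above, it must vanish, by orthogonality if $\widehat\tau>0$ and by Proposition~\ref{liouville}\,(iii) if $\widehat\tau=0$.

\vspace{2mm}\noindent
{\it Third case: $|x_k|/T_k^{1/2m}\to\infty$.} For $y\in\Omega$ let $z=|y|/|x_k|$. For all $t\in(-2T_k,0)$ we have
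$$
w(y,t)\le C(z^{-\sigma}+z^b)\,w(x_k,t_k),\qquad
V_\mu(y)\le C|x_k|^{-2m}z^{-2m},\qquad
\rho_{T_k}^{-2m}\le CT_k^{-1}(1+z^{-2m}).
$$
Hence
$$
|V_\mu\phi_k+g_k|(y,t)\le o(1)\,T_k^{-1}(z^{-\sigma-2m}+z^b)\,w(x_k,t_k).
$$
Since $\sigma+2m<n$, Duhamel's formula and (\ref{kernel}) give $|\phi_k(x_k,t_k)|\le o(1)w(x_k,t_k)$. This contradicts (\ref{point}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inverse}]
Let $\tau>0$. On $t\le-\tau$ the potential is bounded and $w$ lies between positive constants. So for given $f$ and $P$ the first two lines of (\ref{aux}) have a unique solution, and $\|\phi\|<\infty$. The last line is then a square linear system for $P$. By Lemma~\ref{apriori} its kernel is trivial, so it has a solution $P_\tau$.

The $P_\tau$ are bounded and converge along a sequence $\tau\to0$. Since $\phi$ depends affinely on $P$, we obtain a solution of (\ref{aux}) for $\tau=0$ with $\|\phi\|+\|P\|_T\le C\|f\|_*$. By Lemma~\ref{apriori} it is the only one with finite norm, so it depends linearly on $f$. We have $g_P=0$ for $t\ge-T$. The bounds for the derivatives follow from interior estimates on cylinders of radius $T^{1/2m}$.
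\end{proof}

Next we construct the approximate solution. The operator $H$ acts on $r^\beta\R[\log r]$ as a nonzero constant coefficient operator in $\log r$, followed by multiplication with $r^{-2m}$. So it maps this space onto $r^{\beta-2m}\R[\log r]$. Starting from $h_0=r^{-\gamma}$, we can therefore choose $h_j\in r^{2mj-\gamma}\R[\log r]$ with $Hh_j=h_{j-1}$. The function
$$
\Psi=\sum_{j=1}^\ell\frac{\ell!}{(\ell-j)!}\,|t|^{\ell-j}h_j
$$
satisfies
\begin{equation}\label{Psi}
\Psi_t+H\Psi=\ell|t|^{\ell-1}r^{-\gamma}.
\end{equation}
Because $\sigma>\gamma$, the logarithms can be absorbed, and for $r\le1$ and $i\le2m$ we have
\begin{equation}\label{Psibound}
r^{i-2m}|\nabla^i\Psi|+|\Psi_t|\le Cr^{-\sigma}d^{\,2m(\ell-1)}.
\end{equation}
Let $\chi$ be smooth with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. We fix $r_1>0$ with $\overline{B_{2r_1}}\subset\Omega\cap B_1$ and define
$$
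W=\big(1-\chi(r/r_1)\big)\big(U_\mu-\chi(r/\mu)\Psi\big),\qquad E=W_t+(-\Delta)^mW-F(W).
$$

\begin{lemma}\label{error}
For small $T$ we have $\|E\|_*\le C$ and
\begin{equation}\label{close}
\rho^\theta\big(w+|W-U_\mu|\big)\le Cd^{\,\delta/2}\qquad\mbox{in }\Omega\times[-T,0).
\end{equation}
\end{lemma}

\begin{proof}
Let $z=d^q/\rho$. From $\mu=R^q$ and $\rho\le d\le2$ we get
\begin{equation}\label{z}
\frac\mu\rho\le z\le C,\qquad\rho^{\gamma-\sigma}\le Cd^{-\delta/2},\qquad
z^\eta\Big(\frac\rho d\Big)^{2m}\le\Big(\frac{z\rho}{d}\Big)^\eta=d^{\,2\delta}.
\end{equation}
Since $d^{\,2m\ell}=z^\kappa\rho^\kappa$, it follows that $\rho^\theta w=z^\kappa\rho^{\gamma-\sigma}d^{\,\delta}\le Cd^{\,\delta/2}$, and that
\begin{equation}\label{Psismall}
\rho^\theta|\Psi|\le Cz^\kappa(\rho/d)^{2m}\rho^{\gamma-\sigma}\le Cd^{\,\delta}\qquad\mbox{for }\mu\le r\le1 .
\end{equation}
As $W$ and $U_\mu$ are bounded for $r\ge r_1$, this proves (\ref{close}).

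We claim that
\begin{equation}\label{Ebound}
|E|\le C\rho^{-\sigma}d^{\,2m(\ell-1)}\big(z^\eta+d^{\,\delta}\big)\qquad\mbox{for }r\le r_1 .
\end{equation}
Note that $\mu^\kappa=|t|^\ell$ and
$$
\partial_tU_\mu=\frac\ell\kappa\,|t|^{\ell-1}\mu^{-\gamma}(\Lambda U)(r/\mu).
$$
Let first $r\le2\mu$. Then $z\ge1/3$ and
$$
E=\partial_tU_\mu-\big(\partial_t+(-\Delta)^m\big)\big(\chi(r/\mu)\Psi\big)+\big[F(U_\mu)-F(W)\big].
$$
By (\ref{Psibound}) and (\ref{Psismall}) each of the three terms is $O(\mu^{-\sigma}d^{\,2m(\ell-1)})$. Let next $2\mu\le r\le r_1$. Then (\ref{Psi}) gives
$$
E=\big[\partial_tU_\mu-\ell|t|^{\ell-1}r^{-\gamma}\big]+\big[F(U_\mu)-F(U_\mu-\Psi)-F'(u_s)\Psi\big].
$$
By (\ref{tail}) the first bracket is $O(|t|^{\ell-1}r^{-\gamma}(\mu/r)^\eta)$. We have $r^\theta|U_\mu-u_s|\le(\mu/r)^\kappa$, and $|F'(y)-F'(L)|\le C|y-L|$ for bounded $y$. So by (\ref{Psismall}) the second bracket is bounded by $Cr^{-2m}|\Psi|\big((\mu/r)^\kappa+d^{\,\delta}\big)$. This proves (\ref{Ebound}).

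By (\ref{Ebound}) and (\ref{z}),
$$
\rho^{2m}|E|/w\le C(\rho/d)^{2m}d^{-\delta}\big(z^\eta+d^{\,\delta}\big)\le C\qquad\mbox{for }r\le r_1.
$$
For $r\ge r_1$ the function $E$ is bounded and $w$ is bounded away from zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{typeII}]
Let first $I=1$ and $x_1=0$. The function $u=W+\phi$ solves the equation in $\Omega\times[-T,0)$ if
\begin{equation}\label{fixed}
\phi=\mathcal S\big(N(\phi)-E\big),\qquad N(\phi)=F(W+\phi)-F(W)-V_\mu\phi .
\end{equation}
Choose $M$ independent of $T$ with $\|\mathcal SE\|\le M/2$. As $T\to0$ we have $(\rho_T/\rho)^\theta d^{\,\delta/2}\to0$ uniformly: the second factor is small for $r\le T^{1/4m}$, and the first one for $r\ge T^{1/4m}$. By (\ref{close}), therefore, $\rho_T^\theta|W+\phi-U_\mu|\to0$ uniformly for $\|\phi\|\le M$, while $\rho_T^\theta U_\mu\le C$. The function $F'$ is homogeneous of degree $p-1$ and uniformly continuous on bounded sets. Hence
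\begin{equation}\label{lipschitz}
\sup_{\|\phi\|\le M}\ \sup_{\Omega\times[-T,0)}\rho_T^{2m}\,|F'(W+\phi)-V_\mu|\to0\qquad\mbox{as }T\to0 .
\end{equation}
Thus $\|N(\phi_1)-N(\phi_2)\|_*\le o(1)\|\phi_1-\phi_2\|$ in this ball, and $N(0)=0$. For small $T$ the contraction principle gives a solution of (\ref{fixed}). By parabolic regularity $u$ is classical on $[-T/2,0)$. By (\ref{close}),
$$
|u-U_\mu|\le C\rho^{-\theta}d^{\,\delta/2}.
$$
Since $U_\mu$ is comparable to $\rho^{-\theta}$ for $r\le1$, all assertions follow after translating time and renaming $T/2$.

For several points we attach an index $i$ to the objects belonging to $(x_i,\ell_i)$, and take $r_1$ so small that the $W_i$ have disjoint supports. We put
$$
W=\sum_iW_i,\qquad V=\sum_iV_{\mu_i}(\cdot-x_i),\qquad w=\prod_iw_i,\qquad\rho_T=\min_i\rho_{T,i}.
$$
Choose smooth functions $\zeta_i$ with sum $1$ such that $\zeta_i$ vanishes near $x_j$ for $j\ne i$ and $\zeta_2,\dots,\zeta_I\in C_0^\infty(\Omega)$. On the support of $\zeta_i$, the weights $w$ and $w_i$ are comparable, $\rho_T=\rho_{T,i}$ for small $T$, and $V-V_{\mu_i}(\cdot-x_i)$ is bounded. Let
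$$
\widetilde{\mathcal S}f=\sum_i\zeta_i\,\mathcal S_i\big(1_{\operatorname{supp}\zeta_i}f\big).
$$
Then $(\partial_t+(-\Delta)^m-V)\widetilde{\mathcal S}f=f+\mathcal Rf$, where $\mathcal Rf$ comes from the bounded differences of the potentials and from the commutators $[(-\Delta)^m,\zeta_i]$. Proposition~\ref{inverse} gives $\|\mathcal Rf\|_*\le CT^{1/2m}\|f\|_*$. So $\mathcal S=\widetilde{\mathcal S}(1+\mathcal R)^{-1}$ is a uniformly bounded right inverse. The error $E=\sum E_i$ satisfies $\|E\|_*\le C$, and (\ref{lipschitz}) holds with $V$ in place of $V_\mu$ on the support of each $\zeta_i$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
We now use, for $t\ge0$,
$$
w=(1+r)^{-\sigma}\big(1+r+t^{1/2m}\big)^{\sigma-\alpha},\qquad
\|\psi\|=\sup\frac{|\psi|}{w},\qquad\|f\|_*=\sup\frac{(1+r)^{2m}|f|}{w}.
$$
We claim that the solution of $\psi_t+(-\Delta)^m\psi=V_1\psi+f$ with $\psi(\cdot,0)=0$ satisfies $\|\psi\|\le C\|f\|_*$ on every interval $[0,T]$, with $C$ independent of $T$. The left-hand side is finite by (\ref{kernel}) and Gronwall's lemma. If the claim fails, there are solutions with $\|\psi_k\|=1$ and $\|f_k\|_*\to0$, and points as in (\ref{point}). We extend $\psi_k$ by zero to negative times and rescale as in (\ref{innerscale}), with $\lambda_k=1+|x_k|$. A subsequence converges to a nonzero solution of (\ref{ancient}), with parameter $\lim1/\lambda_k$ in the potential. This solution is bounded by $r^{-\sigma}$ if $t_k\lambda_k^{-2m}\to\infty$, and by $Cr^{-\alpha}$ if $t_k\lambda_k^{-2m}$ is bounded. Both contradict Proposition~\ref{liouville}\,(i).

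Let $\phi_0$ solve $\partial_t\phi_0+(-\Delta)^m\phi_0=0$ with initial value $u_0-U$. By (\ref{kernel}),
$$
|\phi_0|\le C\eps(1+r+t^{1/2m})^{-\alpha}\le C\eps w .
$$
Writing $u=U+\phi_0+\psi$, we have to solve the linear problem above with
$$
f=V_1\phi_0+N(\phi_0+\psi),\qquad N(\phi)=F(U+\phi)-F(U)-V_1\phi .
$$
Here $\|V_1\phi_0\|_*\le C\eps$. Since $w\le CU$, the map $N$ has Lipschitz constant $O(\eps)$ on a ball $\|\phi\|\le C\eps$. The contraction principle on $\R^n\times(0,\infty)$ and the uniqueness of bounded solutions complete the proof.
\end{proof}

\section{Self-similar solutions: The oscillatory case}

Here $m=2$ and $pK_0>Q(a)$, and we now put $\kappa=a-\theta$. The profiles in Theorem~\ref{selfsimilar} have to solve
\begin{equation}\label{profile}
\Delta^2\Theta+\tfrac14\Lambda\Theta=F(\Theta).
\end{equation}
With $r^\theta\Theta=L+v$, $D=r\partial_r$ and $\Pi(\nu)=Q(\theta-\nu)-pK_0$, this becomes
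\begin{equation}\label{veq}
\Pi(D)v+\tf14r^4Dv=F(L+v)-F(L)-F'(L)v .
\end{equation}
The polynomial $\Pi$ is monic. Its roots are $\nu_1,\nu_2\in\R$ and $\nu_{3,4}=-\kappa\pm i\omega$, where $\omega>0$, $\nu_2<-\kappa<0<\nu_1$ and $\nu_1+\nu_2=-2\kappa$.

In the variable $\log r$, the function $r^\theta U$ defines a trajectory in the stable manifold of the equilibrium $L$, see \cite{GG}. The standard description of such trajectories \cite[Ch.~13, \S4]{CL} gives
\begin{equation}\label{spiral}
r^\theta U=L+\re(Ar^{\nu_3})+o(r^{-\kappa})\qquad(r\to\infty),
\end{equation}
and this relation may be differentiated three times. If $A=0$, the trajectory is tangential to the eigenvector for $\nu_2$. According to \cite[Proposition~1]{FGK}, no such trajectory corresponds to a regular entire solution. So $A\neq0$.

The linearization of (\ref{veq}) is
\begin{equation}\label{lin}
\Pi(D)v+\tfrac14r^4Dv=0 .
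\end{equation}
For $k=1,3$ it has the Frobenius solutions
$$
v_k=r^{\nu_k}\,{}_1F_3\Big(\frac{\nu_k}4;\Big(1+\frac{\nu_k-\nu_j}4\Big)_{j\ne k};-\Big(\frac r4\Big)^4\Big)=r^{\nu_k}\big(1+O(r^4)\big).
$$
Together with $\overline{v_3}$ and a solution behaving like $r^{\nu_2}$ at the origin, they form a fundamental system. For a radius $r_0>0$ we write $Jv=(v,v',v'',v''')(r_0)$.

\begin{lemma}\label{outer}
For every $r_0>0$ there is a $C^1$ map $\Phi=(\Phi_1,\Phi_2)$ from a neighbourhood of $0\in\R^4$ to $\R^2$, with $\Phi(0)=0$ and the following properties.
\begin{itemize}
\item[(i)] If $v$ solves $(\ref{veq})$ and $\Phi(Jv)=0$, then $v$ exists on $[r_0,\infty)$, satisfies $|v|\le C|Jv|$ there, and has a limit at infinity.
\item[(ii)] The complexified differential at $0$ satisfies $d\Phi(Jv_1)=(1,0)$ and $B:=d\Phi_2(Jv_3)\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\xi=\frac34r^{4/3}$, so that $D=\frac43\xi\partial_\xi$. With $h(v)=F(L+v)-F(L)-K_0v$ and suitable constants $c_j$, equation (\ref{veq}) reads
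$$
\partial_\xi^4v+\tfrac14\partial_\xi v+\sum_{j=1}^3c_j\xi^{j-4}\partial_\xi^jv=(4\xi/3)^{-4}h(v).
$$
For $y=(\partial_\xi v,\partial_\xi^2v,\partial_\xi^3v)$ we therefore consider
$$
\partial_\xi y=\big(M_0+O(\xi^{-1})\big)y+O(\xi^{-4})\,h(v),\qquad v=v_\infty-\int_\xi^\infty y_1 .
$$
The eigenvalues of the constant matrix $M_0$ are the cube roots of $-1/4$. One is negative and two have positive real part. We integrate the stable component from $\xi_0$ and the unstable components from infinity, and use the norm $\sup_{\xi\ge\xi_0}\xi^4|y|$. Near $0$ the resulting integral operator is $C^1$, and its derivative with respect to $y$ is $O(\xi_0^{-1})$. For large $\xi_0$ we thus obtain a $C^1$ family of small solutions, parametrized by $v_\infty$ and by the stable component of $y(\xi_0)$. Their data $Jv$ form a two-dimensional $C^1$ manifold through $0$, which is locally the zero set of a submersion $\Phi$. This gives (i).

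The kernel of $d\Phi$ consists of data of solutions of (\ref{lin}) which are bounded at infinity. So (ii) follows, after a real linear change of $\Phi$, once we know that every nontrivial complex combination of $v_1$ and $v_3$ is unbounded there. If no parameter is a nonpositive integer, one has as $z\to+\infty$, by \cite[\S16.11(ii)]{DLMF},
$$
{}_1F_3(\alpha;b_1,b_2,b_3;-z)=C\,z^{c}\,e^{\frac32z^{1/3}}\Big(\cos\big(\tfrac{3\sqrt3}2z^{1/3}+\pi c\big)+o(1)\Big),
$$
where $C\ne0$ and $3c=\alpha+1-b_1-b_2-b_3$. For $v_k$ we find $c=c_*-\nu_k/4$ with $c_*=-(\kappa+2)/3$. Hence, with $z=(r/4)^4$ and $C_k\neq0$,
$$
v_k=C_k\,z^{c_*}e^{\frac32z^{1/3}}\Big(\cos\big(\tfrac{3\sqrt3}2z^{1/3}+\pi c_*-\tfrac{\pi}4\nu_k\big)+o(1)\Big).
$$
Since $\nu_1-\nu_3$ is not real, the two cosines are linearly independent periodic functions of $z^{1/3}$. The lemma follows.
\end{proof}

We turn to the inner region. Let $\psi_0$ be the regular radial solution of $\Delta^2\psi_0=pU^{p-1}\psi_0$ with $\psi_0(0)=0$ and $\Delta\psi_0(0)=1$. Successive integration shows that $\Delta\psi_0\ge1$ and $\psi_0\ge r^2/(2n)$. We now fix $0<\eta<\min\{\kappa,4\}$ and put $\sigma=a-\eta$.

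\begin{lemma}\label{inner}
We have $\psi_0\sim cr^{\nu_1-\theta}$ at infinity with $c>0$, and $|\psi_0^{(j)}|\le C(1+r)^{\nu_1-\theta-j}$ for $j\le3$. Moreover, there is a linear operator $\mathcal G$ such that, for continuous radial $f$ with $|f|\le(1+r)^{-\sigma-4}$, the function $\psi=\mathcal Gf$ is a regular radial solution of $\Delta^2\psi-pU^{p-1}\psi=f$ with $|\psi^{(j)}|\le C(1+r)^{-\sigma-j}$ for $j\le3$.
\end{lemma}

\begin{proof}
In the variable $\log r\ge0$, the equation for $r^\sigma\psi$ has coefficients which converge exponentially to constants. The limiting characteristic roots $\nu_k+\kappa-\eta$ are simple. The first is positive and the other three have negative real part. So there is an exponential dichotomy \cite{Cop}. It provides a solution operator with the stated bounds for $r\ge1$. It also shows that the homogeneous solutions obeying these bounds form a space $X$ of dimension three. Clearly $\psi_0\notin X$, and the assertions on $\psi_0$ follow from Levinson's theorem \cite[Ch.~3, \S8]{CL}.

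For $r\le1$ we solve the equation with zero data at the origin. The two pieces are joined at $r=1$ by adding a multiple of $\psi_0$ to the inner one and an element of $X$ to the outer one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{selfsimilar}]
Let $0<\mu\le r_0\le1$. For radial functions on $r\le2r_0$ we put
$$
\|\psi\|=\sup\sum_{j=0}^3(\mu+r)^{\sigma+j}|\psi^{(j)}|,\qquad\|f\|_*=\sup\,(\mu+r)^{\sigma+4}|f| .
$$
Rescaling $\mathcal G$ gives a right inverse $\mathcal G_\mu$ of $\Delta^2-pU_\mu^{p-1}$ with $\|\mathcal G_\mu f\|\le C\|f\|_*$ for $f$ supported in $r\le2r_0$. The homogeneous solution $\psi_\mu=\psi_0(r/\mu)/\psi_0(r_0/\mu)$ satisfies $\|\psi_\mu\|\le Cr_0^\sigma$. These constants do not depend on $\mu$ and $r_0$.

Let $\beta\in\R$ and $N_\mu(\phi)=F(U_\mu+\phi)-F(U_\mu)-F'(U_\mu)\phi$. Then $\Theta=U_\mu+\mu^\kappa\psi$ solves (\ref{profile}) in $B_{r_0}$ if
$$
\psi=\beta\psi_\mu+\mathcal G_\mu\Big[\big(1-\chi(r/r_0)\big)\Big(-\tfrac14\mu^{-\kappa}\Lambda U_\mu-\tfrac14\Lambda\psi+\mu^{-\kappa}N_\mu(\mu^\kappa\psi)\Big)\Big].
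$$
By (\ref{spiral}) we have $|\mu^{-\kappa}\Lambda U_\mu|\le C(\mu+r)^{-a}$, so this term is bounded in $\|\cdot\|_*$. Next, $\|\Lambda\psi\|_*\le Cr_0^4\|\psi\|$. Finally,
\begin{equation}\label{relative}
\mu^\kappa|\psi|\le C\mu^\eta\|\psi\|\,U_\mu ,
\end{equation}
so the nonlinear term has Lipschitz constant $O(\mu^\eta)$ on bounded sets. We fix $r_0$ small, and such that $v_1(r_0)>0$. For every $M$ the contraction principle then yields a solution for $|\beta|\le M$ and $\mu\le\mu(M)$, with
$$
\|\psi-\beta\psi_\mu\|\le C+Cr_0^{4+\sigma}|\beta| .
$$
Taking $\psi-\beta\psi_\mu$, as a function of $r/\mu$, as the unknown, one sees that the solution depends continuously on $(\mu,\beta)$. As $r_0$ is small and $\psi_\mu(r_0)=1$,
\begin{equation}\label{beta}
|\psi(r_0)-\beta|\le C_0+|\beta|/2,
\end{equation}
where $C_0$ is independent of $M$.

Let $v=r^\theta\Theta-L$, and define $\widetilde\beta$ by $\widetilde\beta v_1(r_0)=\mu^{-\kappa}v(r_0)-\re\big(A\mu^{-i\omega}v_3(r_0)\big)$. We claim that, as $\mu\to0$ and uniformly for $|\beta|\le M$,
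\begin{equation}\label{jet}
\mu^{-\kappa}Jv=\re\big(A\mu^{-i\omega}Jv_3\big)+\widetilde\beta\,Jv_1+o(1).
\end{equation}
Indeed, by (\ref{spiral}), the bound on $\psi$ and (\ref{veq}), the functions $\mu^{-\kappa}v$ are bounded in $C^4_{\rm loc}((0,r_0])$. Along a subsequence of any given sequence, $A\mu^{-i\omega}\to A_*$ and $\mu^{-\kappa}v$ converges in $C^3_{\rm loc}((0,r_0])$ to a solution $v_*$ of (\ref{lin}). It satisfies $v_*=\re(A_*r^{\nu_3})+O(r^{-\kappa+\eta})$ at the origin. So $v_*-\re(A_*v_3)$ is a solution of (\ref{lin}) of size $O(r^{-\kappa+\eta})$, and hence a multiple of $v_1$. This proves (\ref{jet}).

By (\ref{spiral}) we have $\widetilde\beta v_1(r_0)=r_0^\theta\psi(r_0)+O(1)$. Lemma~\ref{outer}\,(ii) and (\ref{jet}) now give
$$
\mu^{-\kappa}\Phi_1(Jv)=\frac{r_0^\theta\psi(r_0)}{v_1(r_0)}+O(1),\qquad
\mu^{-\kappa}\Phi_2(Jv)=\re\big(AB\mu^{-i\omega}\big)+o(1),
$$
where, for $\mu\le\mu(M)$, the term $O(1)$ is bounded independently of $M$. In view of (\ref{beta}) we may fix $M$ so large that $\pm\Phi_1(Jv)>0$ for $\beta=\pm M$ and all small $\mu$. Since $AB\ne0$, the function $\Phi_2(Jv)$ has opposite signs at any two consecutive small extremal points of $\mu\mapsto\re(AB\mu^{-i\omega})$, for all $|\beta|\le M$. The Poincar\'e--Miranda theorem provides a zero $(\mu_j,\beta_j)$ of $\Phi(Jv)$ in each of the corresponding rectangles, and $\mu_j\to0$.

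By Lemma~\ref{outer}\,(i) these solutions extend to entire solutions $\Theta_j$ of (\ref{profile}). For $r\ge r_0$ we have $r^\theta\Theta_j=L+O(\mu_j^\kappa)$, and $r^\theta\Theta_j$ has a limit at infinity. Together with (\ref{spiral}) and (\ref{relative}), this shows that $\Theta_j/U_{\mu_j}\to1$ uniformly in $\R^n$. For large $j$ the profiles are therefore positive and smooth, and $L_j>0$. Infinitely many of them are distinct, because $\Theta_j(0)\to\infty$.
\end{proof}

\end{document}
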